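\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\IZ}{\mathbb{Z}}\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}\newcommand{\IN}{\mathbb{N}}
\newcommand{\cala}{\mathcal{A}}\newcommand{\calb}{\mathcal{B}}
\newcommand{\cald}{\mathcal{D}}\newcommand{\cale}{\mathcal{E}}
\newcommand{\calh}{\mathcal{H}}\newcommand{\caln}{\mathcal{N}}
\newcommand{\calp}{\mathcal{P}}\newcommand{\calr}{\mathcal{R}}
\newcommand{\caly}{\mathcal{Y}}\newcommand{\calz}{\mathcal{Z}}
\newcommand{\bfK}{\mathbf{K}}\newcommand{\bfF}{\mathbf{F}}
\newcommand{\fA}{\mathfrak{A}}\newcommand{\fC}{\mathfrak{C}}
\newcommand{\COP}{{\mathcal{C}\mathrm{op}}}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\mor}{mor}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Idem}{Idem}\DeclareMathOperator{\dist}{dist}
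\DeclareMathOperator{\cofib}{cofib}\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\title[Further inheritance properties]{Further inheritance properties of the
Farrell-Jones Conjecture for totally disconnected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bartels and L\"uck showed that the $\COP$-Farrell-Jones Conjecture passes to closed
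subgroups and to extensions with compact kernel. We show that it passes along every
homomorphism for which compact open subgroups have locally elliptic preimages, to directed
unions, to suitable extensions with discrete quotient, and to suitable groups acting on
products of trees. We introduce a stronger conjecture which has these properties and also
passes to finite and restricted products. We prove it for totally disconnected groups that
are hyperbolic or act properly and cocompactly on a CAT(0) complex. This settles the
$\COP$-Farrell-Jones Conjecture for groups of finite adelic points and for groups acting
properly and cocompactly on locally finite buildings, with no uniformity in the regularity
assumption.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The $\COP$-Farrell-Jones Conjecture}

A \emph{td-group} is a second countable, locally compact, totally disconnected Hausdorff
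group. All subgroups are closed and all homomorphisms are continuous. An action is
\emph{smooth} if its isotropy groups are open.

The $\COP$-Farrell-Jones Conjecture describes the $K$-theory of the Hecke algebra
$\calh(G;R)$ of a td-group $G$ through the compact open subgroups of $G$. Its coefficients
are the \emph{Hecke categories with $G$-support} of Bartels and
L\"uck~\cite[Definition~5.1]{BLinh}, whose notation we keep. Such a category $\calb$ gives a
category $\calb[T]$ for every smooth $G$-set $T$, and the non-connective $K$-theory spectra
of these categories define a smooth $G$-homology theory $H^G_*(-;\bfK_\calb)$.

An additive category is \emph{regular coherent} if every finitely presented module has a
finite resolution by finitely generated projective modules. It is \emph{$l$-uniformly}
regular coherent if length at most $l$ suffices, see~\cite{BLadd}. Condition (Reg) on
$\calb$ asks that for every $d \ge 0$ there is $l(d)$ such that $\calb[G/U]_\oplus[\IZ^d]$ is
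$l(d)$-uniformly regular coherent for all compact open subgroups $U$.

\begin{conjecture}[$\COP$-Farrell-Jones Conjecture~\cite{BLinh}]\label{con:cop}
If $\calb$ is a Hecke category with $G$-support satisfying (Reg), then the assembly map
\begin{equation}\label{eq:assembly}
H_n^G(E_{\COP}(G);\bfK_\calb) \to K_n(\calb_\oplus)
\end{equation}
is bijective for all $n \in \IZ$.
\end{conjecture}

Let $\fC$ be the class of td-groups for which this holds. It contains the reductive $p$-adic
groups~\cite{BLred}. In rank one T\"onies~\cite{Toe} gave another proof for Hecke algebras,
with slightly more general coefficient rings. The main theorem
of~\cite{BLinh}, Theorem~1.5 there, says that $G \in \fC$ if $G$ admits a proper
homomorphism to a group in $\fC$.

\subsection{The main theorem about inheritance}

A td-group is \emph{locally elliptic} if every compact subset lies in a compact subgroup.
Equivalently, it is an ascending union of compact open subgroups. Examples are unipotent
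$p$-adic groups and countable locally finite groups.

\begin{theorem}\label{the:inheritance}
A td-group $G$ belongs to $\fC$ in each of the following cases.
\begin{enumerate}[(i)]
\item There is a homomorphism $\alpha \colon G \to Q$ with $Q \in \fC$ such that
$\alpha^{-1}(U)$ is locally elliptic for every compact open subgroup $U \subseteq Q$.
\item $G$ is a directed union of open subgroups that belong to $\fC$.
\item There is a homomorphism $\alpha \colon G \to Q$ to a countable discrete group which
satisfies the $K$-theoretic Farrell-Jones Conjecture with coefficients in additive
categories, and $\alpha^{-1}(V) \in \fC$ for every virtually cyclic $V \subseteq Q$.
\item $G$ acts smoothly and without inversions on simplicial trees $Y_1,\dots,Y_k$. In
$Y_1 \times \dots \times Y_k$ the isotropy groups of vertices belong to $\fC$, and those of
edges are locally elliptic.
\end{enumerate}
\end{theorem}

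The theorem of Bartels and L\"uck is the case of (i) in which all $\alpha^{-1}(U)$ are
compact. In (i) the image need not be closed and the kernel need not be compact. Extensions
of locally elliptic groups are locally elliptic~\cite[Section~4.D]{CH}, so (i) covers every
extension with locally elliptic kernel. Case (iv) covers amalgamated products and
HNN-extensions over compact open subgroups.

\subsection{Products and non-positive curvature}

For discrete groups the Farrell-Jones Conjecture also passes to finite products,
see~\cite{Lue}. The usual proof does not apply to $\fC$, because (Reg) is lost when one factor
is moved into the coefficients. We therefore introduce in Definition~\ref{def:arboreal} the
\emph{arboreal Farrell-Jones Conjecture}, which assumes no regularity. Fundamental groupoids
of products of $G$-graphs play in it the role of the virtually cyclic subgroups. Let $\fA$ be
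the class of td-groups satisfying it.

\begin{theorem}\label{the:arboreal}\
\begin{enumerate}[(a)]
\item We have $\fA \subseteq \fC$. For $G \in \fA$ the map~\eqref{eq:assembly} is bijective
as soon as $\calb[G/U]_\oplus[\IZ^d]$ is regular coherent for all $d$ and all compact open
subgroups $U$.
\item Theorem~\ref{the:inheritance} remains true with $\fC$ replaced by $\fA$ throughout.
\item The class $\fA$ is closed under finite products and under countable restricted products
with respect to compact open subgroups.
\item The class $\fA$ contains every td-group that acts simplicially, smoothly, properly and
cocompactly on a simplicial complex with an invariant CAT(0) metric. An invariant metric with
an equivariant conical consistent geodesic bicombing suffices, see
Assumption~\ref{ass:X}.
\end{enumerate}
\end{theorem}

\subsection{Consequences}

\begin{corollary}\label{cor:examples}
The following groups, their finite products, and all subgroups of these products belong to
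$\fA$, and so satisfy Conjecture~\ref{con:cop}.
\begin{enumerate}[(i)]
\item Td-groups acting smoothly, properly and cocompactly on a locally finite building or
CAT(0) cube complex.
\item Hyperbolic td-groups.
\item The points of a linear algebraic group over a non-Archimedean local field, or over the
finite adeles of a global field.
\item Countable discrete groups satisfying the $K$-theoretic Farrell-Jones Conjecture with
coefficients in additive categories.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:Hecke}
Let $G \in \fA$ and let $R$ be a regular Noetherian ring with $\IQ \subseteq R$. Then
$H_n^G(E_\COP(G);\bfK_R) \to K_n(\calh(G;R))$ is bijective for all $n$. Moreover
$K_n(\calh(G;R)) = 0$ for $n<0$, and $K_0(\calh(G;R))$ is generated by the images of the
groups $K_0(\calh(U;R))$ for compact open $U$.
\end{corollary}

The introduction of~\cite{BLred} raises the case of general buildings, where the proof given
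there needs the additional hypothesis~\cite[Assumption~2.7]{BLalm}. It also suggests that
uniform regularity of $R$ should be unnecessary. The corollaries confirm both expectations
for the $\COP$-assembly map. We do not use the results of~\cite{BLred}, so we also obtain a
new proof of Conjecture~\ref{con:cop} for reductive $p$-adic groups.

We do not know whether $\fA = \fC$, or whether $\fC$ itself is closed under products. We do
not prove closure under arbitrary extensions, which is open for discrete groups as well. The
$\mathcal{C}\mathrm{vcy}$-Farrell-Jones Conjecture of~\cite{BLred} is not addressed.

\subsection{The method and earlier work}

The proof of Theorem~\ref{the:arboreal}~(d) uses a transfer to large balls followed by the
geodesic flow, as do~\cite{BLflow,Weg,BLred}. The use of bicombings to treat hyperbolic and
CAT(0) groups together is due to Kasprowski and R\"uping~\cite{KRhyp}. The detection of the
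cofiber of the assembly map in sequence categories follows~\cite{BLR,BKW}.

The new step replaces the long thin covers of the flow space. We write the quotient of the
flow space as a finite union of \emph{flow-invariant} subsets of dimension at most one, by
an induction on dimension related to that in~\cite{KRcov}. A neighborhood of each subset
maps to a graph. Periodic orbits and their stabilizers then need no separate treatment.

The price is a vanishing theorem for the Nil-terms of products of graphs. It extends
Waldhausen's theorem for one tree~\cite{Wal} and rests on the d\'evissage theorem of Burklund
and Levy~\cite{BuL}. Our smash product is the familiar one from the theory of Hopf algebras.
It takes the place of the diagonal tensor product of~\cite[Section~7]{BLinh}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Hecke rings and assembly maps}

\subsection{The definition of a Hecke ring with $G$-support}

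\begin{definition}
A \emph{Hecke ring with $G$-support} is a ring $H$, not necessarily unital, with a compact
subset $\supp(h) \subseteq G$ for each $h \in H$, subject to the following axioms.
\begin{enumerate}[(H1)]
\item We have $\supp(h) = \emptyset$ if and only if $h=0$. Moreover
$\supp(h-h') \subseteq \supp(h) \cup \supp(h')$ and
$\supp(hh') \subseteq \supp(h) \cdot \supp(h')$.
\item If $A \subseteq G$ is open and closed, every $h$ is a sum $h|_A + h|_{G \setminus A}$ of
elements supported in $A$ and in $G \setminus A$.
\item For every finite subset of $H$ and every open subgroup $U$ there is an idempotent $p$,
supported in $U$, with $ph=h=hp$ for all $h$ in the subset.
\end{enumerate}
\end{definition}

By (H1) the decomposition in (H2) is unique. Let $H|_A$ be the group of elements supported in
$A$. For points $x,x'$ of a smooth $G$-set put $G_{x,x'} = \{g \mid gx=x'\}$. Uniqueness gives
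\begin{equation}\label{eq:cut}
(h'h)|_{G_{x,x''}} = \sum_{x'} h'|_{G_{x',x''}} \cdot h|_{G_{x,x'}}.
\end{equation}

A Hecke category $\calb$ with $G$-support yields the Hecke ring
\[
H(\calb) = \bigoplus_{B,B'} \colim_{L,L'} \mor_\calb(B|_L,B'|_{L'}).
\]
Here $L$ and $L'$ run through the open subgroups of $\supp(B)$ and $\supp(B')$. The structure
maps are $\varphi \mapsto i \circ \varphi \circ r$, with $i$ and $r$ from \emph{Support
cofinality}. As $r \circ i = \id$, they are injective and respect composition and supports.
The identities of the objects $B|_L$ give (H3). The compact sets $\supp(\varphi) \cap A$ and
$\supp(\varphi) \setminus A$ are invariant under small $L'$ and $L$, so \emph{Morphism
Additivity} gives (H2).

\subsection{The smash product}

A \emph{smooth dg $G$-category} $\calr$ is a small dg category whose morphism complexes are
bounded complexes of free abelian groups, with a $G$-action that is smooth on objects and
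morphisms. We use cohomological degrees and call $\calr$ \emph{graded} if its differentials
vanish. Ordinary categories with smooth action, in particular smooth $G$-groupoids and
$G$-sets, are included by linearization.

The non-unital dg category $\calr \# H$ has the objects of $\calr$, and
\begin{gather*}
\mor(y,y') = \bigoplus_{y'' \in Gy} \calr(y'',y') \otimes H|_{G_{y,y''}},\\
(r' \otimes h') \circ (r \otimes h) = \sum_{gG_r \in G/G_r} (r' \circ gr) \otimes h'|_{gG_r}h.
\end{gather*}
Composition is associative by~\eqref{eq:cut}. The construction is functorial in $\calr$. The
idempotents $\id_y \otimes p$ with $\supp(p) \subseteq G_y$ are local units, and we write
$(y,p)$ for the corresponding projective modules.

We use the same symbol for a linear category and for the ring which is the sum of its
morphism groups. In this sense $\calr \# H = \calr \otimes H$. The support of an element is
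the union of the supports of its coefficients in a $\IZ$-basis of $\calr$. For a graded
$\calr$ this makes $\calr \# H$ a graded Hecke ring with $G$-support. Modules are unitary
right modules unless stated otherwise.

For a smooth $\calr$-$\calr'$-bimodule $M$ the same formula defines a bimodule
$M \# H = M \otimes H$. The map $H \otimes M \to M \otimes H$ sending $h \otimes m$ to
$\sum gm \otimes h|_{gG_m}$ is bijective. Its inverse is obtained by cutting $h$ into pieces
on which $g^{-1}m$ is constant. Hence
\begin{equation}\label{eq:flip}
M \# H \cong (\calr \# H) \otimes_\calr M \quad \text{as left $\calr \# H$-modules.}
\end{equation}
In particular $M \# H$ is flat on the left if $M$ is projective on the left.

Let $\Proj(\calr \# H)$ be the category whose objects are finite tuples of objects with a
closed idempotent matrix $p$ of degree $0$. Its morphisms are the matrices $\varphi$ with
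$p'\varphi p = \varphi$. Let $\bfK_H(\calr)$ be the non-connective $K$-theory spectrum of its
category $\Perf(\calr \# H)$ of perfect modules. We use that $K$-theory is Morita invariant,
commutes with filtered colimits, and sends localization sequences to fiber
sequences~\cite{Sch}.

\begin{lemma}\label{lem:basic}
The following identifications are natural in $T$, $\calr$ and $\caly$.
\begin{enumerate}[(i)]
\item $\Proj(T \# H(\calb)) \simeq \Idem(\calb[T]_\oplus)$ for smooth $G$-sets $T$.
\item $\bfK_H(\calr \otimes \calp) \simeq \bfK_{\calp \# H}(\calr)$ for a smooth $G$-groupoid
$\calp$.
\item For $\alpha \colon G \to Q$, the supports $\alpha(\supp(h))$ make $H$ a Hecke ring
$\alpha_*H$ with $Q$-support, and $\bfK_{\alpha_*H}(\caly) = \bfK_H(\alpha^*\caly)$ for smooth
$Q$-groupoids $\caly$.
\item For an open subgroup $L$ there is a Hecke ring $H_L$ with $L$-support such that
$\bfK_{H_L}(\caly) \simeq \bfK_H(G \times_L \caly)$ for smooth $L$-groupoids $\caly$.
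\end{enumerate}
\end{lemma}

\begin{proof}
(i) The functor $(x,B) \mapsto (x,\id_B)$ is fully faithful. By (H3) every object is a
retract of a sum of objects $(x,\id_{B|_L})$, and these are isomorphic to objects in the image.

(ii) Forgetting the object of $\calp$ is a functor that induces an isomorphism of rings.

(iii) This is immediate from the definitions.

(iv) Choose $\gamma_x \in x$ for all $x \in G/L$. Let
$H_L = (G/L) \# H = \bigoplus_{x,x'} H|_{G_{x,x'}}$, and give $h \in H|_{G_{x,x'}}$ the support
$\gamma_{x'}^{-1}\supp(h)\gamma_x$. Then $[\gamma_x,y] \mapsto y$ defines a functor
$(G \times_L \caly) \# H \to \caly \# H_L$ that induces an isomorphism of rings.
\end{proof}

\subsection{The assembly map of a groupoid}

For a smooth $G$-groupoid $\caly$ the powers $\caly^{\bullet+1}$ form a simplicial
$G$-groupoid. Put
\[
\bfF_H(\caly;\calr) = \cofib\bigl(|\bfK_H(\calr \otimes \caly^{\bullet+1})| \to
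\bfK_H(\calr)\bigr), \qquad \bfF_H(\caly) = \bfF_H(\caly;G/G).
\]
This takes disjoint unions in the variable $\calr$ to sums. We call $\caly$
\emph{sufficient} if $\bfF_H(\caly)=0$ for all Hecke rings $H$ with $G$-support. By
Lemma~\ref{lem:basic}~(ii) we then have $\bfF_H(\caly;\calp)=0$ for all smooth $G$-groupoids
$\calp$.

Let $S_G = \coprod_U G/U$, where $U$ runs through the compact open subgroups. Then
$|S_G^{\bullet+1}|$ is a model for $E_\COP(G)$. The $G$-homology theory commutes with
realization, and its value on a smooth $G$-set $T$ is the $K$-theory of
$\calb[T]$, see~\cite[Section~4.2]{BLinh}. So $\bfF_{H(\calb)}(S_G)$ is the cofiber
of~\eqref{eq:assembly}.

\begin{lemma}\label{lem:formal}\
\begin{enumerate}[(i)]
\item If the projection $\calr \otimes \caly \to \calr$ has an equivariant section, then
$\bfF_H(\caly;\calr)=0$. This applies if $\calr$ is a groupoid with a $G$-functor to $\caly$.
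\item If $\bfF_H(\caly;\calz^q)=0$ for $q \ge 0$ and $\bfF_H(\calz;\caly^p)=0$ for $p \ge 1$,
then $\bfF_H(\calz)=0$.
\item If $\caly$ is sufficient and there is a $G$-functor $\caly \to \calz$, then $\calz$ is
sufficient. Finite products of sufficient groupoids are sufficient, and so are their
restrictions along homomorphisms.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The spectrum $\bfF_H(\caly;\calr)$ is a retract of $\bfF_H(\caly;\calr \otimes \caly)$. The
latter vanishes because $\caly \times \caly^{\bullet+1} \to \caly$ has an extra degeneracy.

(ii) Consider $\bfK_H(\caly^p \times \calz^q)$, $p,q \ge 0$, as a bisimplicial spectrum
augmented in both directions. Its total cofiber is zero if we realize first in $p$. It is
$\bfF_H(\calz)$ if we realize first in $q$.

(iii) The first claim follows from (i) and (ii). For products, realize the bisimplicial
spectrum along the diagonal. For restrictions use Lemma~\ref{lem:basic}~(iii).
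\end{proof}

We call $H$ \emph{regular} if $\Proj((G/U) \# H[\IZ^d])$ is regular coherent for all $d \ge 0$
and all compact open $U$. Here the elements of $\IZ^d$ do not contribute to supports.

\begin{lemma}\label{lem:elliptic}
Let $T$ be a smooth $G$-set with locally elliptic isotropy groups.
\begin{enumerate}[(i)]
\item $\bfF_H(S_G;T)=0$.
\item If $\Proj((G/U) \# H)$ is regular coherent for all compact open $U$, then so is
$\Proj(T \# H)$. The same holds for $l$-uniform regular coherence.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $T=G/L$, where $L$ is an ascending union of compact open subgroups $L_i$.
Supports are compact, so $\Proj((G/L \times \calp) \# H)$ is the colimit of the categories
$\Proj((G/L_i \times \calp) \# H)$ for every $\calp$. Thus (i) follows from
Lemma~\ref{lem:formal}~(i).

For (ii), a finitely presented module is induced from some $(G/L_i) \# H$. Induction is the
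tensor product with $M \# H$, where $M = \IZ[G/L_i]$ is a bimodule over the discrete
categories $G/L_i$ and $G/L$. It is exact by~\eqref{eq:flip}. So it carries a finite
resolution by finitely generated projectives to one of the same length.
\end{proof}

\section{Products of graphs}\label{sec:graphs}

A \emph{$G$-graph} is a simplicial complex of dimension at most one with a smooth simplicial
$G$-action without inversions. If $Y$ is a $G$-invariant union of components of a finite
product of $G$-graphs, let $\Pi Y$ be its fundamental groupoid based at the barycenters of the
cells. This is a smooth $G$-groupoid. The goal of this section is the following.

\begin{proposition}\label{pro:graphs}
Let $Y$ be as above and let $H$ be regular. Suppose that the edges of $Y$ have locally
elliptic isotropy groups, and that $\bfF_H(S_G;T)=0$ for the set $T$ of vertices of $Y$. Then
$\bfF_H(S_G;\Pi Y)=0$.
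\end{proposition}

\subsection{The localization sequence of a graph}

Let $Y$ be a single $G$-graph and $O$ its set of simplices. A \emph{flag} is a pair $a=(e,v)$
of an edge and one of its endpoints. Let $\calp$ be the category with object set $O$ and one
arrow $a \colon e \to v$ for every flag. Its groupoid completion is $\Pi = \Pi Y$.

Flags $a=(e,v)$ and $b=(e',v')$ form a \emph{consecutive} pair $(a,b)$ if $e' \ne e$ and $v'$
is the endpoint of $e$ other than $v$. Let $\caln$ be the following graded $G$-category. Its
objects are the flags. The group $\caln(a,b)$ is $\IZ$ in degree $0$ if $a=b$, is $\IZ$ in
degree $1$ if $(a,b)$ is consecutive, and is zero otherwise. Composites of two morphisms of
degree $1$ vanish.

\begin{lemma}\label{lem:localization}
For graded $\calr$ there are a fiber sequence and an equivalence
\[
\bfK_H(\calr \otimes \caln) \to \bfK_H(\calr \otimes \calp) \to \bfK_H(\calr \otimes \Pi),
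\qquad \bfK_H(\calr \otimes O) \xrightarrow{\simeq} \bfK_H(\calr \otimes \calp),
\]
both natural in $\calr$.
\end{lemma}

\begin{proof}
Put $H' = \calr \# H$, $\Lambda = \calp \# H'$ and $\Lambda' = \Pi \# H'$. In $\Lambda$ there
are no morphisms from vertices to edges. So $\Perf(\Lambda)$ has a semi-orthogonal
decomposition into the parts given by vertices and by edges, and additivity yields the
equivalence.

Let $\calp^+$ be the dg category obtained from $\calp$ by adjoining the cone $C_a$ of each
arrow $a$. The complex of morphisms from $C_a$ to $C_b$ is
\[
\IZ\calp(e,e') \oplus \IZ\calp(v,v') \to \IZ\calp(e,v')
\]
in degrees $0$ and $1$. Its cohomology is $\caln(a,b)$, and for a consecutive pair it equals
$\caln(a,b)$. Hence $a \mapsto C_a$ is an equivariant dg functor $\caln \to \calp^+$ which is
a homotopy equivalence on morphism complexes.

If $p \in H'$ is an idempotent of degree $0$ supported in $G_a$, then $(C_a,p)$ is the cone of
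$a \otimes p \colon (e,p) \to (v,p)$. Thus $\calp^+ \# H'$ is Morita equivalent to $\Lambda$,
and $\Perf(\caln \# H')$ is the thick subcategory of $\Perf(\Lambda)$ generated by these cones.

The nerve of $\calp$ is a graph and therefore aspherical. So restriction of derived categories
$D(\IZ\Pi) \to D(\IZ\calp)$ is fully faithful, and its image consists of the modules on which
all arrows act by quasi-isomorphisms. A dg $\Lambda$-module $M$ has an underlying
$\IZ\calp$-module. We have $\Lambda \cong H' \otimes \IZ\calp$ as right $\IZ\calp$-modules, and
$\IZ\Pi$ is free over $\IZ$. So~\eqref{eq:flip} gives
$\Lambda' \simeq \Lambda \otimes^L_{\IZ\calp} \IZ\Pi$, and on underlying modules
\[
M \otimes^L_\Lambda \Lambda' \simeq M \otimes^L_{\IZ\calp} \IZ\Pi.
\]
Unit and counit of the adjunction between $D(\Lambda)$ and $D(\Lambda')$ can therefore be
tested on underlying modules. It follows that $D(\Lambda') \to D(\Lambda)$ is fully faithful,
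with image the modules on which all arrows act by quasi-isomorphisms.

The map $M(v) \to M(e)$ given by $a$ is the directed union of its retracts
$M(v)p \to M(e)p$. So this image is the right orthogonal of the compact objects $(C_a,p)$. By
the localization theorem of Neeman and Thomason~\cite{Nee}, $\Perf(\Lambda')$ is the idempotent
completion of the quotient of $\Perf(\Lambda)$ by the thick subcategory they generate.
\end{proof}

\subsection{D\'evissage}

We use the following result~\cite[Theorem~1.3]{BuL}. Consider an exact functor of small
idempotent complete stable $\infty$-categories whose source has a bounded $t$-structure. If its
image generates the target and it is fully faithful on the heart, then it induces an
equivalence on connective $K$-theory.

\begin{lemma}\label{lem:devissage}
Let $\calr$ be graded with object set $T$. Assume that $\calr$ vanishes in negative degrees and
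is the discrete category $T$ in degree $0$. If $H$ is regular and $T$ has locally elliptic
isotropy groups, then $\bfK_H(T) \to \bfK_H(\calr)$ is an equivalence.
\end{lemma}

\begin{proof}
Put $\Lambda = T \# H$ and $\Gamma = \calr \# H$. By Lemma~\ref{lem:elliptic}, $\Perf(\Lambda)$
has a bounded $t$-structure whose heart consists of the finitely presented modules. The degree
$q$ part $\Gamma^q$ is a flat left $\Lambda$-module by~\eqref{eq:flip}, and
$\Gamma^0 = \Lambda$. For $M,M'$ in the heart we get
\[
\operatorname{Hom}_{D(\Gamma)}\bigl(M' \otimes^L_\Lambda \Gamma,
M \otimes^L_\Lambda \Gamma[-i]\bigr)
= \bigoplus_{q \ge 0} \operatorname{Ext}_\Lambda^{-i-q}(M',M \otimes_\Lambda \Gamma^q).
\]
This vanishes for $i>0$ and is $\operatorname{Hom}_\Lambda(M',M)$ for $i=0$. So
$K_n(\Lambda) \to K_n(\Gamma)$ is bijective for $n \ge 0$.

The same applies to $H[\IZ^d]$. By the fundamental theorem of $K$-theory, $K_{-d}(-)$ is a
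natural retract of $K_0(-[\IZ^d])$. This gives the negative degrees.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:graphs}}

Let $Y$ be an invariant union of components of $Y_1 \times \dots \times Y_k$. For
$I \subseteq \{1,\dots,k\}$ the category
$\bigotimes_{j \in I} \caln_j \otimes \bigotimes_{j \notin I} O_j$ is a disjoint union indexed
by the components of the product. Let $\calr_I$ be its part over $Y$, and let $T_I$ be the
object set of $\calr_I$. Then $\calr_\emptyset = T_\emptyset$ is the set of cells of $Y$. For
$I \ne \emptyset$ every isotropy group of $T_I$ fixes an edge of $Y$.

Apply Lemma~\ref{lem:localization} to one factor after the other. All maps in it respect the
decomposition by components. Hence, for every smooth $G$-groupoid $\calz$,
\begin{equation}\label{eq:cells}
\bfF_H(\calz;\calr_I)=0 \text{ for all } I \quad \Longrightarrow \quad \bfF_H(\calz;\Pi Y)=0.
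\end{equation}

Now take $\calz=S_G$. For $I \ne \emptyset$, Lemma~\ref{lem:devissage} applies to
$\calr_I \otimes S_G^q$ for all $q \ge 0$. So $\bfF_H(S_G;\calr_I) \simeq \bfF_H(S_G;T_I)$, which
vanishes by Lemma~\ref{lem:elliptic}. For $I=\emptyset$ we use the hypothesis for the vertices
and Lemma~\ref{lem:elliptic} for the other cells. \qed

\section{Inheritance}

This section proves Theorem~\ref{the:inheritance} and parts (a), (b) and (c) of
Theorem~\ref{the:arboreal}.

\subsection{The arboreal Farrell-Jones Conjecture}

\begin{definition}\label{def:arboreal}
A $G$-groupoid is \emph{arboreal} if it is a disjoint union of groupoids $\Pi Y$, where each
$Y$ is an invariant union of components of a finite product of $G$-graphs and has locally
elliptic isotropy groups. The group $G$ satisfies the \emph{arboreal Farrell-Jones Conjecture}
if there is a sufficient arboreal $G$-groupoid.
\end{definition}

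Finite products of arboreal groupoids are arboreal. If $L$ is open and $\caly$ is an arboreal
$L$-groupoid, then $G \times_L \caly$ is arboreal, because $G \times_L \prod_j Y_j$ is a union
of components of $\prod_j (G \times_L Y_j)$. A locally elliptic group lies in $\fA$, as the
point is then arboreal.

\begin{proof}[Proof of Theorem~\ref{the:arboreal}~(a)]
The hypothesis says that $H = H(\calb)$ is regular. Let $\caly$ be sufficient and arboreal.
Proposition~\ref{pro:graphs} and Lemma~\ref{lem:elliptic} give $\bfF_H(S_G;\caly^p)=0$ for
$p \ge 1$. So $\bfF_H(S_G)=0$ by Lemma~\ref{lem:formal}~(ii).
\end{proof}

\subsection{Locally elliptic preimages}

We prove case (i) of Theorem~\ref{the:inheritance} for both classes. Under its hypothesis the
preimage of every locally elliptic subgroup of $Q$ is locally elliptic. So $\alpha^*$ preserves
arboreal groupoids, and Lemma~\ref{lem:formal}~(iii) proves the case of $\fA$.

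For $\fC$, let $\calb$ be a Hecke category with $G$-support satisfying (Reg), and put
$H=H(\calb)$. Define $\ind_\alpha \calb$ by the formulas of~\cite[Section~4.1]{BLinh}. Its
objects are pairs $(B,q)$ with $q \in Q$. A morphism $(B,q) \to (B',q')$ is a morphism
$\varphi \colon B \to B'$, with support $q'\alpha(\supp(\varphi))q^{-1}$.

In~\cite{BLinh} the image of $\alpha$ is assumed to be closed, but $\ind_\alpha\calb$ is a Hecke
category with $Q$-support for every $\alpha$. The axiom \emph{Subgroups} passes to images.
\emph{Translation} is given by $\id_B \colon (B,q) \to (B,q'q)$. For \emph{Morphism Additivity}
pull the given decomposition back to $\supp(\varphi)$. For \emph{Support cofinality} put
$(B,q)|_L = (B|_{L'},q)$ with $L' = \supp(B) \cap \alpha^{-1}(q^{-1}Lq)$.

For a smooth $Q$-set $T$ consider the natural functor
\[
\calb[\alpha^*T] \to (\ind_\alpha \calb)[T], \qquad (x,B) \mapsto (x,(B,1)).
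\]
It is fully faithful. It is an equivalence, since $\id_B$ is an isomorphism from
$(q^{-1}x,(B,1))$ to $(x,(B,q))$. Lemma~\ref{lem:elliptic}~(ii), applied to $H[\IZ^d]$, shows
that $\ind_\alpha\calb$ satisfies (Reg). As $Q \in \fC$, we get $\bfF_H(\alpha^*S_Q)=0$.

Every compact subgroup of $Q$ lies in a compact open subgroup, so there is a $G$-map
$S_G \to \alpha^*S_Q$. Thus $\bfF_H(\alpha^*S_Q;S_G^q)=0$ for $q \ge 1$ as well. Finally
$\bfF_H(S_G;(\alpha^*S_Q)^p)=0$ for $p \ge 1$ by Lemma~\ref{lem:elliptic}~(i).
Lemma~\ref{lem:formal}~(ii) gives $\bfF_H(S_G)=0$.

\subsection{Directed unions and discrete quotients}

\begin{lemma}\label{lem:isotropy}
Let $T$ be a smooth $G$-set.
\begin{enumerate}[(i)]
\item If its isotropy groups lie in $\fC$ and $\calb$ satisfies (Reg), then
$\bfF_{H(\calb)}(S_G;T)=0$.
\item If its isotropy groups lie in $\fA$, there is an arboreal groupoid $\calz_T$ such that
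$\bfF_H(\calz;T)=0$ for all $H$ and all $\calz$ receiving a $G$-functor from $\calz_T$.
\item If $T$ is sufficient and its isotropy groups lie in $\fC$ or in $\fA$, then so does $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) and (ii) we may assume $T=G/L$. Note that $G/L \times \calz^m = G \times_L \calz^m$.

(i) The subcategory $\calb|_L$ of objects and morphisms supported in $L$ is a Hecke category
with $L$-support. By \emph{Translation}, $\calb|_L[T'] \to \calb[G \times_L T']$ is an
equivalence for every smooth $L$-set $T'$, compare~\cite[Lemma~5.5]{BLinh}. So $\calb|_L$
satisfies (Reg). Since $|S_G^{\bullet+1}|$ restricts to a model for $E_\COP(L)$, the spectrum
in question is the cofiber of the assembly map for $L$ and $\calb|_L$.

(ii) Choose a sufficient arboreal $L$-groupoid $\caly$ and put $\calz_T = G \times_L \caly$.
The restriction of $\calz$ to $L$ receives a functor from $\caly$ and is therefore sufficient.
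Now apply Lemma~\ref{lem:basic}~(iv).

(iii) By Lemma~\ref{lem:formal}~(ii) it is enough to treat $T^p$ for $p \ge 1$. For $\fC$, the
isotropy groups of $T^p$ lie in $\fC$ by case (i) of Theorem~\ref{the:inheritance}, and
assertion (i) applies. For $\fA$ we have
$\bfF_H(\calz_T;T^p) \simeq \bfF_{T^{p-1} \# H}(\calz_T;T)=0$.
\end{proof}

In case (ii) of Theorem~\ref{the:inheritance}, let $G = \bigcup_i G_i$ and
$T = \coprod_i G/G_i$. As supports are compact, $\bfF_H(T) \simeq \colim_i \bfF_H(T;G/G_i)$.
This vanishes by Lemma~\ref{lem:formal}~(i). So $T$ is sufficient and
Lemma~\ref{lem:isotropy}~(iii) applies.

In case (iii) it remains, for the same reason, to show that the $Q$-set $T = \coprod_V Q/V$ is
sufficient. Here $V$ runs through the virtually cyclic subgroups. A Hecke ring $H$ with
$Q$-support is a $Q$-graded ring $\bigoplus_q H_q$. Let $\cala$ be the additive category
generated by pairs $(q,p)$, where $q \in Q$ and $p \in H_1$ is idempotent, with
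\[
\mor((q,p),(q',p')) = p'H_{q'q^{-1}}p.
\]
The group $Q$ acts on $\cala$ by right multiplication on $q$. For a $Q$-set $T'$, the category
$\cala \ast_Q T'$ of~\cite{BR} has morphism groups
$\mor((A,t),(A',t')) = \bigoplus_{gt=t'} \mor_\cala(A,A'g)$. So $((q,p),t) \mapsto (qt,p)$
identifies its idempotent completion naturally with $\Proj(T' \# H)$. Hence $\bfF_H(T)$ is the
cofiber of the Farrell-Jones assembly map for $Q$ and $\cala$, and it vanishes.

\subsection{Products of trees}

In case (iv) put $Y = Y_1 \times \dots \times Y_k$. There is exactly one morphism between any
two objects of $\Pi Y$. So $\Proj((\Pi Y \times \calp) \# H) \to \Proj(\calp \# H)$ is an
equivalence for all $\calp$, and $\bfF_H(\calz) \simeq \bfF_H(\calz;\Pi Y)$. For $\fC$ the claim
now follows from Proposition~\ref{pro:graphs} and Lemma~\ref{lem:isotropy}~(i).

For $\fA$, let $Y_j'$ be the $G$-graph whose vertices are the flags of $Y_j$ and whose edges are
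the consecutive pairs. Send the generator of $\caln_j(a,b)$ to its tensor product with the edge
from $a$ to $b$. This defines an equivariant section of
$\caln_j \otimes \Pi Y_j' \to \caln_j$. For $I \ne \emptyset$ the groupoid
\[
\calz_I = \Pi\Bigl(\prod_{j \in I} Y_j' \times \prod_{j \notin I} O_j\Bigr)
\]
is arboreal, and $\calr_I \otimes \calz_I \to \calr_I$ has an equivariant section. The isotropy
groups of $T_\emptyset$ lie in $\fA$. Put
$\calz = \calz_{T_\emptyset} \amalg \coprod_{I \ne \emptyset} \calz_I$. By
Lemmas~\ref{lem:formal}~(i) and~\ref{lem:isotropy}~(ii), $\bfF_H(\calz;\calr_I)=0$ for all $I$
and $H$. By~\eqref{eq:cells}, $\calz$ is sufficient. This completes the proofs of
Theorem~\ref{the:inheritance} and Theorem~\ref{the:arboreal}~(b).

\subsection{Direct products}

Let $\caly_i$ be a sufficient arboreal $G_i$-groupoid for $i=1,2$. Then $\caly_1 \times \caly_2$
is an arboreal $G_1 \times G_2$-groupoid, and it is sufficient by Lemma~\ref{lem:formal}~(iii).
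A restricted product of groups $G_i$ with respect to compact open subgroups $U_i$ is the
directed union of the open subgroups $G_1 \times \dots \times G_n \times \prod_{i>n} U_i$. This
proves Theorem~\ref{the:arboreal}~(c).

\section{The flow space}

\begin{assumption}\label{ass:X}
The group $G$ acts simplicially, smoothly, properly and cocompactly on a simplicial complex
$X$. The topology of $X$ is induced by an invariant metric $d$. There is an equivariant choice
of constant speed geodesics $\sigma_{x,y} \colon [0,1] \to X$ from $x$ to $y$ which is
\emph{conical},
\[
d(\sigma_{x,y}(t),\sigma_{x',y'}(t)) \le (1-t)d(x,x') + td(y,y'),
\]
and \emph{consistent}: subsegments of chosen geodesics are chosen geodesics, up to
reparametrization.
\end{assumption}

This holds for CAT(0) metrics. It implies that $X$ is locally finite, finite-dimensional,
contractible and proper as a metric space. We keep the assumption in this section and the next.

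\subsection{Construction of the flow space}

The construction is that of~\cite{BLflow,KRhyp}. Let $c_{x,y} \colon \IR \to X$ be equal to $x$
on $(-\infty,0]$, follow $\sigma_{x,y}$ at unit speed, and then stay at $y$. On $1$-Lipschitz
maps $\IR \to X$ put
\[
(\Phi_tc)(s) = c(s+t), \qquad d(c,c') = \tfrac12 \int_\IR d(c(s),c'(s))e^{-|s|}\,ds.
\]
This metric induces the topology of locally uniform convergence. Let $Z$ be the closure of the
set of all $\Phi_tc_{x,y}$. By the Arzel\`a-Ascoli Theorem, $c \mapsto c(0)$ is a proper map
$Z \to X$. So $G$ acts continuously, isometrically, properly and cocompactly on $Z$, commuting
with the flow $\Phi$. The quotient $W = G \backslash Z$ is a compact metric space with a flow.
Direct estimates give
\begin{gather}
d(\Phi_tc,\Phi_tc') \le e^{|t|}d(c,c'), \label{eq:lipschitz}\\
d(c,c') \le 2e^{-m} + \sup_{|s| \le m} d(c(s),c'(s)). \label{eq:window}
\end{gather}

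Let $c \in Z$, $x=c(-m)$ and $y=c(m)$. Then
\begin{equation}\label{eq:shape}
c(s) = c_{x,y}(s-a) \text{ for } |s| \le m, \text{ with some } a \in [-m,m-d(x,y)].
\end{equation}
Indeed, this holds for the translates of the $c_{x',y'}$ by consistency, and it passes to
limits. In particular $\Phi_tc=c$ with $t \ne 0$ forces $c$ to be constant. By compactness of
$W$ we obtain the following.

\begin{lemma}\label{lem:noreturn}
For $m,\eta>0$ there is $\eta'>0$ such that $\Phi_{[0,t]}z$ has diameter at most $\eta$ whenever
$|t| \le m$ and $d(z,\Phi_tz) \le \eta'$.
\end{lemma}

\subsection{Decomposition into one-dimensional invariant subsets}

We use the dimension theory of separable metric spaces~\cite{Eng}. A countable union of closed
subsets of dimension at most $k$ has dimension at most $k$. A space of dimension $k$ is a union
of $k+1$ zero-dimensional subsets, and has a countable base with boundaries of dimension less
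than $k$. A compact metric space has dimension at most $k$ if it admits maps with arbitrarily
small fibers to compact spaces of dimension at most $k$.

\begin{proposition}\label{pro:decomposition}
The space $W$ is a finite union of flow-invariant subsets $W^0,\dots,W^J$ of dimension at most
one.
\end{proposition}

\begin{proof}
\emph{Step 1: $W$ is finite-dimensional.} By~\eqref{eq:shape}, the restriction of $c$ to
$[-m,m]$ is determined by $c(-m)$, $c(m)$ and $\int_{-m}^m d(c(-m),c(s))\,ds$. These data define
a map $W \to (G \backslash (X \times X)) \times \IR$. Its fibers have diameter at most $2e^{-m}$
by~\eqref{eq:window}. The target is a CW-complex of dimension $D = 2\dim X+1$. So
$\dim W \le D$.

The fixed set of the flow on $W$ is thus a union of $D+1$ zero-dimensional sets, and these are
invariant. It remains to decompose its complement $W'$.

\emph{Step 2: cross sections.} Let $w \in W'$. Choose $\tau>0$ and a continuous function $f$ with
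$f(\Phi_\tau w)>f(w)$. Put $\theta(x) = \int_0^\tau f(\Phi_sx)\,ds$. Its derivative along the
flow is $f(\Phi_\tau x)-f(x)$. So there are a compact neighborhood $B$ of $w$ and $\epsilon>0$
such that $t \mapsto \theta(\Phi_tx)$ is strictly increasing on $[-2\epsilon,2\epsilon]$ for all
$x \in B$. Put $S = \{x \in B \mid \theta(x)=\theta(w)\}$. Then $\Phi$ is injective on
$S \times [-\epsilon,\epsilon]$, and $\Phi_\IR S$ is a neighborhood of $w$. Choose countably many
such pairs $(S_a,\epsilon_a)$ with $W' = \Phi_\IR\Sigma$, where $\Sigma = \bigcup_a S_a$.

Let $C \subseteq S_a$ be compact and let $I$ be a compact interval of length at most
$\min(\epsilon_a,\epsilon_b)$. The compact set $\{(x,t) \in C \times I \mid \Phi_tx \in S_b\}$
maps injectively to $C$, and bijectively onto $\Phi_IC \cap S_b$. Hence the latter has dimension
at most $\dim C$. By the sum theorem, if $E \subseteq \Sigma$ is $\sigma$-compact, then its
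\emph{saturation} $\Phi_\IR E \cap \Sigma$ is $\sigma$-compact and has the same dimension.

\emph{Step 3: induction.} We construct saturated $\sigma$-compact sets
$\Sigma = E_D \supseteq \dots \supseteq E_{-1} = \emptyset$ with $\dim E_k \le k$. Given $E_k$,
choose a countable base of $E_k$ whose boundaries have dimension less than $k$. Let $E_{k-1}$
be the saturation of the union of these boundaries. Then $E_k \setminus E_{k-1}$ is saturated
and has dimension at most zero.

The invariant sets $\Phi_\IR(E_k \setminus E_{k-1})$ cover $W'$. Each is the countable union of
its intersections with compact sets $\Phi_IS_a$, where $I$ has length $\epsilon_a$. Such an
intersection is homeomorphic to $(S_a \cap E_k \setminus E_{k-1}) \times I$, and so has dimension
at most one. The sum theorem finishes the proof.
\end{proof}

\subsection{Maps to graphs}

Graphs carry the path metric with edges of length one.

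\begin{lemma}\label{lem:maps}
There are invariant open sets $\Omega_0,\dots,\Omega_J \subseteq Z$, $G$-graphs $Y_j$ with compact
isotropy groups, and continuous $G$-maps $u_j \colon \Omega_j \to Y_j$, such that every flow line
lies in some $\Omega_j$.
\end{lemma}

\begin{proof}
For $z \in Z$ choose a compact open subgroup $U \supseteq G_z$. By properness there is an open
ball $B$ around $z$ with $gB \cap B = \emptyset$ for $g \notin U$. It gives a continuous $G$-map
$GB \to G/U$. So, with $\pi \colon Z \to W$ the projection, there are a finite open cover
$\{V_m\}$ of $W$ and continuous $G$-maps $\psi_m \colon \pi^{-1}(V_m) \to G/U_m$ with $U_m$
compact open.

Fix $j$. Since $\dim W^j \le 1$, there is a cover of $W^j$ by relatively open sets
$V_m' \subseteq V_m$, no three of which meet. Put
\[
V_m'' = \{w \in V_m \mid \dist(w,V_m') < \dist(w,W^j \setminus V_m')\}.
\]
These sets are open in $W$ and cover $W^j$. No three of them meet. Indeed, for $w$ in three of
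them, choose a point in each $V_m'$ which is closer to $w$ than $W^j \setminus V_m'$ is. The
closest of these three points lies in all three sets $V_m'$.

Let $\Omega_j = \pi^{-1}(\bigcup_m V_m'')$. It is covered by the open sets
$\pi^{-1}(V_m'') \cap \psi_m^{-1}(gU_m)$, and no three of these meet. Let $Y_j$ be the nerve.
Adjacent vertices have different indices $m$, so there are no inversions. Define $u_j$ by
normalizing the functions $\min(1,\dist(-,Z \setminus V))$, where $V$ runs through the cover.
\end{proof}

Put $\caly = \Pi(Y_0 \amalg \dots \amalg Y_J)$. This is an arboreal groupoid. A path in $Y_j$
gives a morphism of $\caly$, by moving its endpoints to the barycenters of their carriers.

For $\delta>0$, a \emph{$\delta$-chain} of length $l$ is a sequence $z_0,\dots,z_l$ in $Z$ in
which each step is either a \emph{flow step} $z_k = \Phi_{t_k}z_{k-1}$ with specified
$|t_k| \le 1$, or a \emph{jump} with $d(z_{k-1},z_k) \le \delta$. For a jump put $t_k=0$. Let
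$d^\delta(z,z') \in \IN \cup \{\infty\}$ be the minimal length of a $\delta$-chain from $z$ to
$z'$. This distance is $G$-invariant.

\begin{proposition}\label{pro:cocycle}
For each $n \ge 1$ there are $\delta>0$ and a cover of $Z$ by invariant sets $Z^0,\dots,Z^J$ with
the following property. Let $B$ be the $n$-neighborhood of some $Z^j$ for $d^\delta$. Then there
are a $G$-map $u$ from $B$ to the objects of $\caly$, and morphisms
$\gamma(z',z) \colon u(z) \to u(z')$ for $z,z' \in B$ with $d^\delta(z,z') \le n$, such that
\[
\gamma(gz',gz) = g\gamma(z',z), \qquad \gamma(z'',z) = \gamma(z'',z') \circ \gamma(z',z),
\]
and $g \mapsto \gamma(z',gz)$ is locally constant, wherever these expressions are defined.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:maps} and compactness of $W$ there is $\epsilon>0$ such that the open sets
\[
Z^j = \{z \mid \dist(\Phi_{[-5n,5n]}z, Z \setminus \Omega_j) > 2\epsilon\}
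\]
cover $Z$. The set $C_j = \{z \mid \dist(z,Z \setminus \Omega_j) \ge \epsilon\}$ is closed and
cocompact, so $u_j$ is uniformly continuous on it. Choose $\eta \le \epsilon$ such that, for all
$j$, points of $C_j$ at distance at most $\eta$ have images at distance less than $1/2$. Choose
$\eta' \le \eta$ by Lemma~\ref{lem:noreturn} with $m=5n$. Put $\delta = \eta'/(5ne^{5n})$.

Consider a $\delta$-chain of length $l \le 5n$ with $z_0 \in Z^j$. By~\eqref{eq:lipschitz}, each
of its points is within $\eta'$ of $\Phi_sz_0$, where $s$ is the signed flow time accumulated so
far. This includes the points traversed during flow steps. So the chain stays in $C_j$. It
defines a path in $Y_j$: apply $u_j$ to the flow steps, and use shortest paths for the jumps.

Open balls of radius $1/2$ in $Y_j$ are convex trees. So this path is homotopic, relative to its
endpoints, to $u_j(\Phi_{[0,t]}z_0)$ followed by the shortest path to $u_j(z_l)$, where
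$t = \sum t_k$. If the chain is closed, then $d(z_0,\Phi_tz_0) \le \eta'$, so $\Phi_{[0,t]}z_0$ has
diameter at most $\eta$. The resulting loop is then null-homotopic.

After conjugating with a chain from $Z^j$, we see that every closed chain of length at most $3n$
based in $B$ gives a null-homotopic loop. Let $u(z)$ be the carrier of $u_j(z)$, and let
$\gamma(z',z)$ be given by any chain of length at most $n$ from $z$ to $z'$. This is well
defined, equivariant and multiplicative. For $g$ close to $g_0$ we have
$d(gz,g_0z) \le \delta$ and $u_j(gz)=u_j(g_0z)$. Thus $\gamma(g_0z,gz)=\id$, which gives local
constancy.
\end{proof}

\subsection{The map from $X$ to the flow space}

Fix $x_0 \in X$ and let $B_r$ be the closed ball of radius $r$ around it. The next estimate is a
variant of the one in~\cite{BLflow}.

\begin{lemma}\label{lem:flow}
For $n \ge 1$ and $\delta>0$ there are $\lambda>0$ and a continuous map $f \colon X \to Z$ with
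the following properties.
\begin{enumerate}[(i)]
\item If $x \in B_{\lambda+n}$ and $\beta = d(x_0,gx_0) \le n$, then
$d^\delta(f(gx),gf(x)) \le \beta+2$.
\item If $x' = c_{x_0,x}(s)$ with $s \ge \lambda$, then $d(f(x),f(x')) \le \delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $m$ with $2e^{-m} \le \delta/2$. Choose $\tau \ge m+n$ with
$2n(2m+n)/(\tau-m) \le \delta/2$. Put $\lambda = \tau+m$ and $f(x) = \Phi_\tau c_{x_0,x}$. In (ii),
$f(x)$ and $f(x')$ agree on $[-m,m]$ by consistency, and~\eqref{eq:window} applies.

For (i) put $y=gx_0$, $w=gx$, $l=d(y,w)$ and $l'=d(x_0,w)$. Then $|l-l'| \le \beta$. For
$|s-\tau| \le m$ compare $c_{y,w}(s)$ with $c_{x_0,w}(s+l'-l)$. If $s \ge l$, both are $w$.

Otherwise $v=l-s$ satisfies $0<v \le \min(2m+n,l')$, and $l \ge \tau-m$. The two points are
$\sigma_{y,w}(1-v/l)$ and $\sigma_{x_0,w}(1-v/l')$. Passing through $\sigma_{x_0,w}(1-v/l)$, their
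distance is at most
\[
\frac{v\beta}{l} + \frac{v|l-l'|}{l} \le \frac{2n(2m+n)}{\tau-m} \le \frac{\delta}{2}.
\]
By~\eqref{eq:window} we get $d(gf(x),\Phi_{l'-l}f(gx)) \le \delta$, which proves (i).
\end{proof}

\section{Proof of the conjecture for non-positively curved groups}

We prove that the groupoid $\caly$ of the previous section is sufficient. This is
Theorem~\ref{the:arboreal}~(d).

Fix a Hecke ring $H$. For a functor $\cala$ from smooth $G$-groupoids to additive categories,
let $\bfF(\cala)$ be the cofiber of $|\bfK(\cala(\caly^{\bullet+1}))| \to \bfK(\cala(G/G))$. For
$\cala_H(\calp) = \Proj(\calp \# H)$ we have $\bfF(\cala_H) = \bfF_H(\caly)$. For every $n \ge 1$
choose $\delta_n$ and $Z_n^0,\dots,Z_n^J$ by Proposition~\ref{pro:cocycle}, and put
$d_n = d^{\delta_n}$.

\subsection{The sequence categories}

Consider sequences $I=(I_n)_{n \ge 1}$ of countable sets. Each $i \in I_n$ is labelled by an
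object $y_i$ of $\calp$, a point $z_i \in Z$ and a \emph{height} $\ell_i \in \IN$. We require that
each $I_n$ has only finitely many elements of any given height.

A \emph{matrix} $\varphi \colon I \to I'$ is a sequence of column-finite matrices whose entries
$\varphi_i^{i'} \colon y_i \to y_{i'}$ are morphisms of $\calp \# H$. Two such sequences are
identified if they agree for large $n$. We call $\varphi$ \emph{controlled} if for every $L$
there is $C$ such that, for all large $n$,
\[
\ell_i \le L \text{ and } g \in \supp(\varphi_i^{i'}) \quad \Longrightarrow \quad
\ell_{i'} \le C \text{ and } d_n(z_{i'},gz_i) \le C.
\]
Sums and products of controlled matrices are controlled.

Let $\overline{\cald}(\calp)$ be the additive category of pairs $(I,p)$ with $p$ a controlled
idempotent matrix. Its morphisms are the controlled matrices with $p'\varphi p=\varphi$. Let
$\cald(\calp)$ be the full subcategory of objects whose heights are bounded independently of $n$.

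Omitting the labels $z_i$ and $\ell_i$ and the control condition gives a category
$\overline{\cale}(\calp)$. Let $\cale(\calp)$ be its full subcategory in which all $I_n$ are
finite. There are forgetful functors $\overline{\cald} \to \overline{\cale}$ and
$\cald \to \cale$, and a diagonal functor $\Delta \colon \cala_H \to \cale$. All of these are
natural in $\calp$.

\begin{lemma}\label{lem:diagonal}
The map $\bfF(\Delta)$ is injective on homotopy groups.
\end{lemma}

\begin{proof}
We have $\cale \simeq \colim_m \prod_{n \ge m} \cala_H$, and $\bfF$ commutes with this colimit.
Each diagonal $\cala_H \to \prod_{n \ge m} \cala_H$ has a natural retraction.
\end{proof}

\subsection{The vanishing result}

\begin{proposition}\label{pro:vanishing}
We have $\bfF(\cald)=0$.
\end{proposition}

\begin{proof}
For a sequence $B=(B_n)$ of invariant subsets of $Z$, let $\cald_B \subseteq \cald$ consist of the
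objects with $z_i \in B_n$ for $i \in I_n$. Let $B^{+r}$ be the sequence of $r$-neighborhoods for
the distances $d_n$.

Suppose first that $B \subseteq (Z^j)^{+r}$ for some $j$ and $r$. Changing finitely many $B_n$ does
not affect $\cald_B$ up to equivalence. So we may assume that Proposition~\ref{pro:cocycle}
provides $u$ and $\gamma$ on every $B_n$. Define
\[
s \colon \cald_B(\calp) \to \cald_B(\caly \times \calp)
\]
as follows. Replace $y_i$ by $(u(z_i),y_i)$. For large $n$, the function
$g \mapsto \gamma(z_{i'},gz_i)$ is defined and locally constant on the support of each entry
$\varphi_i^{i'}$. Using (H2), cut the entry into finitely many pieces $\varphi_{i,\gamma}^{i'}$ on
whose supports this function has the value $\gamma$. Replace the entry by
$\sum_\gamma \gamma \otimes \varphi_{i,\gamma}^{i'}$. The identity
\[
\gamma(z'',g'gz) = \gamma(z'',g'z') \circ g'\gamma(z',gz)
\]
shows that $s$ respects composition. It is natural in $\calp$ and is a section of the projection.
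So $\bfF(\cald_B)$ is a retract of $\bfF(\cald_B(\caly \times -))$, which vanishes by the extra
degeneracy.

Next let $B = B' \cup B''$, and consider the square of inclusions
\[
\begin{array}{ccc}
\bigcup_r \cald_{B'' \cap B'^{+r}} & \longrightarrow & \cald_{B''}\\
\downarrow & & \downarrow\\
\bigcup_r \cald_{B \cap B'^{+r}} & \longrightarrow & \cald_B.
\end{array}
\]
For fixed $n$, elements $g$ near $1$ satisfy $d_n(z_i,gz_i) \le 1$ for all $i$ in the finite set
$I_n$. So by (H3) every object is a retract of one with the same labels and diagonal $p$. We may
restrict to these objects without changing $K$-theory.

Such an object splits into its parts over $B'^{+r}$ and over the complement. A morphism to or
from an object over some $B'^{+r_0}$ factors through the first part for large $r$. Hence both rows
are Karoubi filtrations. The induced functor of quotients is fully faithful for the same reason.
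It is essentially surjective, since every object is isomorphic in the quotient to its part over
$B''$. Karoubi filtrations induce fiber sequences in non-connective $K$-theory~\cite{CP}. So the
square becomes a homotopy pushout after applying $\bfK$, and hence after applying $\bfF$.

We now show by induction on $j$ that $\bfF(\cald_B)=0$ whenever
$B \subseteq (Z^0 \cup \dots \cup Z^j)^{+r}$ for some $r$. Take
$B' = B \cap (Z^0 \cup \dots \cup Z^{j-1})^{+r}$ and $B'' = B \cap (Z^j)^{+r}$. Then $\bfF$ vanishes on
the upper row by the first part of the proof, and on the lower left corner by induction. The case
$j=J$ gives the claim.
\end{proof}

\subsection{The transfer}

\begin{proposition}\label{pro:transfer}
The map $\bfK(\Delta)$ factors over $\bfK(\cald)$, naturally in $\calp$.
\end{proposition}

\begin{proof}
\emph{Step 1: the chain complexes.} Choose $\lambda_n$ and $f_n$ by Lemma~\ref{lem:flow} for $n$
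and $\delta_n$. Let $X_n$ be an iterated barycentric subdivision of $X$ with mesh $\eta_n \le 1$.
We take it so fine that points of $B_{\lambda_n+n+2}$ at distance at most $\eta_n$ have
$f_n$-images at distance at most $\delta_n$.

The canonical ordering of vertices orients the simplices invariantly. So the simplicial chain
complex $C_*(X_n)$ consists of permutation modules. Label a simplex $\sigma$ with barycenter
$b_\sigma$ by $z_\sigma = f_n(b_\sigma)$ and by the least $\ell_\sigma \in \IN$ with
$b_\sigma \in B_{\lambda_n+\ell_\sigma}$. We call a sequence of integer matrices controlled if it
satisfies the control condition with $g=1$ at all non-zero entries. The boundary operator
$\partial$ is controlled.

Consider the homotopy
\[
h(x,t) = c_{x_0,x}\bigl(\lambda_n + (1-t)\max(0,d(x_0,x)-\lambda_n)\bigr)
\]
from the identity to a map into $B_{\lambda_n}$. By induction over the cells of $X_n \times [0,1]$,
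choose a cellular approximation which is the identity at $t=0$ and maps each closed cell $e$ into
the smallest subcomplex containing $h(e)$. It gives a chain map $\rho$ and a chain homotopy $D$
between the identity and $\rho$. The image of $\rho$ lies in the finite $G_{x_0}$-invariant
subcomplex $X_n'$ of simplices contained in $B_{\lambda_n+1}$.

Let $\ell_\sigma \le n$, and let $\sigma'$ occur in $D\sigma$ or $\rho\sigma$. Then $b_{\sigma'}$ is
within $\eta_n$ of a point $h(x,t)$ with $x \in \sigma$. By Lemma~\ref{lem:flow}~(ii) and the choice
of $\eta_n$, we get $d_n(z_{\sigma'},z_\sigma) \le 3$ and $\ell_{\sigma'} \le \ell_\sigma+2$. So $\rho$
and $D$ are controlled.

\emph{Step 2: the functor.} For a finite matrix $\varphi$ over $\calp \# H$ and $q$-simplices
$\sigma,\sigma'$ of $X_n$ put
\[
\widehat{\varphi}_{(\sigma,i)}^{(\sigma',i')} = \varphi_i^{i'}|_{G_{\sigma,\sigma'}}.
\]
The index $(\sigma,i)$ has the labels $y_i$, $z_\sigma$ and $\ell_\sigma$. The matrix
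$\widehat{\varphi}$ is column-finite, as supports are compact. It is controlled by
Lemma~\ref{lem:flow}~(i), as $d(x_0,gx_0)$ is bounded on the supports of the entries of $\varphi$.
We have $\widehat{\psi\varphi} = \widehat{\psi}\widehat{\varphi}$ by~\eqref{eq:cut}. Since
$\partial$ is equivariant, it commutes with $\widehat{\varphi}$.

Send an object $p$ of $\cala_H(\calp)$ to the complex given by the idempotents $\widehat{p}$ and
the differential $\partial\widehat{p}$. This defines a functor $\operatorname{tr}$ from
$\cala_H(\calp)$ to chain complexes of dimension $\dim X$ over $\overline{\cald}(\calp)$, strictly
natural in $\calp$.

\emph{Step 3: finiteness.} We claim that $\operatorname{tr}(p)$ is a homotopy retract of a bounded
complex over $\cald(\calp)$. By (H3) it suffices to treat an object $(y,p)$ with
$\supp(p) \subseteq G_y \cap G_{x_0}$. Then $\widehat{p}$ is block diagonal with respect to the
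simplices in $X_n'$ and the remaining ones. The block of $X_n'$ is a subcomplex over
$\cald(\calp)$, since its heights are at most $1$. The chain map $\widehat{p}\rho\widehat{p}$ factors
through this subcomplex. It is homotopic to the identity $\widehat{p}$ by
$\widehat{p}D\widehat{p}$. This proves the claim.

The dg category of all such homotopy retracts contains $\cald(\calp)$ and is Morita equivalent to
it. So $\operatorname{tr}$ induces a natural map $\bfK(\cala_H) \to \bfK(\cald)$.

\emph{Step 4: comparison with the diagonal.} The augmentations $C_0(X_n) \to \IZ$ are equivariant.
Over $\overline{\cale}(\calp)$ they define a chain map $\operatorname{tr}(p) \to \Delta(p)$, natural
in $p$ and $\calp$. As $X$ is contractible, the augmented complexes have contractions $D'$ by
column-finite integer matrices. Then $\widehat{p}D'\widehat{p}$ contracts the cone of this chain
map, where $\widehat{p}=p$ in degree $-1$. Hence the composite
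$\bfK(\cala_H) \to \bfK(\cald) \to \bfK(\cale)$ is naturally homotopic to $\bfK(\Delta)$.
\end{proof}

By Propositions~\ref{pro:vanishing} and~\ref{pro:transfer}, the map $\bfF(\Delta)$ is null. So
$\bfF_H(\caly)=0$ by Lemma~\ref{lem:diagonal}. This completes the proof of
Theorem~\ref{the:arboreal}.

\section{Examples and consequences for Hecke algebras}

\subsection{Proof of Corollary~\ref{cor:examples}}

By Theorem~\ref{the:arboreal}~(b) and (c) it suffices to treat the four listed cases.

(i) The realization of a building is a CAT(0) complex~\cite{Dav}. Cube complexes become simplicial
after barycentric subdivision. Apply Theorem~\ref{the:arboreal}~(d).

(ii) A hyperbolic td-group acts smoothly, properly and cocompactly on a connected, locally finite,
Gromov hyperbolic graph, namely a Cayley-Abels graph~\cite{CH}. Let $X$ be the injective hull of its
vertex set. By Lang~\cite[Theorem~1.1 and Proposition~1.3]{Lan}, $X$ is a proper, locally finite
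polyhedral complex within bounded distance of the vertex set, and automorphisms of the graph act by
cellular isometries. So the action is proper and cocompact, and $X$ is finite-dimensional.

The points of $X$ are functions on the vertex set, and on compact subsets of $X$ the topology is
that of pointwise convergence. Hence the action is continuous. Being cellular, it is smooth.

An injective space has a conical bicombing, and $X$ has finite combinatorial dimension. By Descombes
and Lang~\cite[Theorems~1.1 and~1.2]{DL}, a proper space with these properties has a unique convex
geodesic bicombing, and this bicombing is consistent. It is equivariant by uniqueness. So the
barycentric subdivision of $X$ satisfies Assumption~\ref{ass:X}.

(iii) Let $F$ be a non-Archimedean local field. Then $\PGL_n(F) \in \fA$ by (i), and $\IZ \in \fA$ by
its action on the line. The valuation of the determinant gives a proper homomorphism
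$\GL_n(F) \to \PGL_n(F) \times \IZ$. So $\GL_n(F) \in \fA$. Over the finite adeles, $\GL_n$ is a
restricted product of such groups. The points of any linear algebraic group form a subgroup of some
$\GL_n$.

(iv) A virtually cyclic group acts properly on a point or a line, so it lies in $\fA$. Apply case (iii)
of Theorem~\ref{the:inheritance} for $\fA$ to the identity map. \qed

\subsection{Proof of Corollary~\ref{cor:Hecke}}

Let $\calb$ be the Hecke category associated to $\calh(G;R)$ in~\cite[Section~6.3]{BLinh}. For compact
open $U$, the category $\calb[G/U]_\oplus[\IZ^d]$ is Morita equivalent to $\calh(U;R)[\IZ^d]$. This ring
is the directed union of its direct factors $R[U/U'][\IZ^d]$, where $U'$ runs through the open normal
subgroups of $U$. These factors are regular Noetherian rings, since $R$ is one and $\IQ \subseteq R$. So
Theorem~\ref{the:arboreal}~(a) applies.

The negative $K$-groups of these factors vanish. Hence $\bfK_{H(\calb)}(S_G^{\bullet+1})$ is a simplicial
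connective spectrum. Its realization is connective, and $\pi_0$ of the realization is a quotient of
$\pi_0\bfK_{H(\calb)}(S_G) = \bigoplus_U K_0(\calh(U;R))$. \qed

\end{document}
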